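# Hausdorff dimension of very singular linear forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge2$ and $w>n$ we determine the Hausdorff dimension of the set of linear forms in $n$ variables with uniform Diophantine exponent $w$. We also find the packing dimension of the analogous sets for simultaneous approximation, which is discontinuous in the exponent when $n\ge3$.

**Résumé. Dimension de Hausdorff des formes linéaires très singulières.** Pour $n\ge2$ et $w>n$, nous déterminons la dimension de Hausdorff de l'ensemble des formes linéaires en $n$ variables d'exposant diophantien uniforme $w$. Nous obtenons aussi la dimension de packing des ensembles analogues pour l'approximation simultanée ; elle est discontinue en l'exposant lorsque $n\ge3$.

## 1. Introduction

By Dirichlet's theorem, every $\xi\in\mathbb R^n$ satisfies
$$\psi_\xi(Q):=\min\{\|x\cdot\xi\|:\ x\in\mathbb Z^n,\ 0<|x|\le Q\}\le Q^{-n}\qquad(Q\in\mathbb N),$$
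where $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to $\mathbb Z$. The vectors with $\psi_\xi(Q)=o(Q^{-n})$ are called singular. For $n\ge2$ they form a set of Hausdorff dimension $n^2/(n+1)$, by theorems of Cheung [3] and Cheung and Chevallier [4]. Here we ask for an improvement by a power of $Q$, and study
$$S_n(w):=\{\xi\in\mathbb R^n:\ \widehat\omega(\xi)=w\},\qquad \widehat\omega(\xi):=\liminf_{Q\to\infty}\frac{-\log\psi_\xi(Q)}{\log Q}.$$
Call $\xi$ *totally irrational* if $1,\xi_1,\dots,\xi_n$ are linearly independent over $\mathbb Q$. This is automatic when $\widehat\omega(\xi)<\infty$.

The problem of finding $\dim_H S_n(w)$ goes back to R. C. Baker [1] in 1977. For the totally irrational vectors of exponent at least $w$, he obtained the lower bound $n-2+n/w$ and upper bounds of the form $n-2+O(1/w)$. Yavid [12] and Rynne [10] improved the lower bound for $w$ near $n$. The case $n=2$ was solved by Bugeaud, Cheung and Chevallier [2] for $w\ge2+\sqrt2$, and by Das, Fishman, Simmons and Urbański [5, 6] for all $w$. For general $n$, the latter authors found the packing dimension, and estimated the Hausdorff dimension as $w\to n$ and as $w\to\infty$. To our knowledge, its exact value was not known for any $n\ge3$ and $n<w<\infty$.

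**Theorem 1.1.** *Let $n\ge2$ and $w_n=\frac12\bigl(n+2+\sqrt{n^2+4}\bigr)$. Then*
$$\dim_H S_n(w)=\begin{cases} n-\left(\dfrac{\sqrt{w-n}+\sqrt{w^2+2w-n}}{w+1}\right)^{2}, & n<w\le w_n,\\[3mm] n-2+\dfrac nw, & w_n\le w<\infty.\end{cases}\tag{1}$$
*The set of totally irrational $\xi$ with $\widehat\omega(\xi)\ge w$ has the same dimension.*

Thus Baker's lower bound is sharp exactly when $w\ge w_n$. For example, $\dim_H S_3(4)=(53-2\sqrt{21})/25=1.7533\ldots$, whereas his bound is $7/4$. In Section 3 we apply part of the argument to simultaneous approximation, and disprove the continuity conjecture of [5].

The upper bound rests on the idea with which Kenyon, Peres and Solomyak [7] found the dimension of the set of binary sequences satisfying $x_kx_{2k}=0$; a related step appears in McMullen [8]. They split the digits into fibres, each only partly visible at a given scale, and add up the contributions of the fibres. The local dimension at the $\ell$-th scale then equals the expected answer plus a multiple of $u_\ell-u_{\ell-1}$, where $u_\ell$ is a digit frequency. These errors need not be small, but they telescope. In our setting the fibres are the levels crossed by the successive minima of a lattice, the scales depend on $\xi$, and $u_\ell$ measures the dimension lost at earlier scales.

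The reduction to a combinatorial problem is the variational principle of [6]. Our extremal examples extend the self-similar ones used there for $n=2$. We do not determine the Hausdorff dimension for systems of several linear forms, or for simultaneous approximation with $n\ge3$.

## 2. Proof of Theorem 1.1

We use the parametric geometry of numbers of Schmidt and Summerer [11] and Roy [9]. For $q\ge0$, let $L_{\xi,j}(q)$ be the logarithm of the $j$-th successive minimum of $\mathbb Z^{n+1}$ with respect to the body
$$\{(x_0,x):\ |x|\le1,\ |x_0+x\cdot\xi|\le e^{-q}\},$$
and put $L_\xi=(L_{\xi,1},\dots,L_{\xi,n+1})$. Then $\xi$ is totally irrational if and only if $L_{\xi,1}(q)\to\infty$, and
$$\limsup_{q\to\infty}\frac{L_{\xi,1}(q)}q=\frac1{1+\widehat\omega(\xi)}.\tag{2}$$

A *system* is a continuous piecewise linear map $P:[q_0,\infty)\to\mathbb R^{n+1}$, with finitely many breakpoints in each bounded interval, such that:

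- **(S1)** $P_1\le\dots\le P_{n+1}$ and $P_1(q)+\dots+P_{n+1}(q)=q$;
- **(S2)** on each interval of linearity, one block of coinciding components $P_r=\dots=P_{r'}$ rises and the others are constant;
- **(S3)** $P_1+\dots+P_j$ is convex on every interval where $P_j<P_{j+1}$.

Condition (S3) means that once the rising block lies in $\{1,\dots,j\}$, it stays there until $P_j$ meets $P_{j+1}$. With $r$ as in (S2), put $\delta(q)=n+1-r$. Let $\underline\delta(P)$ and $\overline\delta(P)$ be the lower and upper limits of $\frac1q\int_{q_0}^q\delta$ as $q\to\infty$.

**Proposition 2.1** (Das, Fishman, Simmons and Urbański [6]). *Let $\mathcal F$ be a Borel family of continuous maps $[0,\infty)\to\mathbb R^{n+1}$, closed under bounded perturbations, and let $X=\{\xi:\ L_\xi\in\mathcal F\}$. Then*
$$\dim_H X=\sup\underline\delta(P),\qquad \dim_P X=\sup\overline\delta(P),$$
*where the suprema are over the systems $P\in\mathcal F$.*

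This is the case of $1\times n$ matrices in [6]. The templates $f$ used there correspond to systems through $P_j(q)=f_j(\tau)+\tau/n+\mathrm{const}$, with $q=(1+1/n)\tau$. The starting time $q_0$ is immaterial, since $P$ may be replaced by $P(\cdot+q_0)-\frac{q_0}{n+1}(1,\dots,1)$.

We now split $\int\delta$ into fibres. Call $y$ a *level* if it is not the value of a component at $q_0$ or at a breakpoint. This excludes only countably many numbers. Put
$$K_y(q):=\#\{j:\ P_j(q)>y\}.$$
This function of $q$ is nondecreasing, and it jumps when the rising block passes $y$. Define the *cost* of a jump from $K$ to $K'$ to be $K(K'-K)$. Let $C_y(q)$ be the total cost of the jumps at level $y$ up to time $q$.

**Proposition 2.2.** *Let $P$ be a system with $P_1(q_0)>0$, and let $z=P_{n+1}(q_0)$.*

**(i)** *For each $s\in\mathbb R$,*
$$\Delta_s(q):=\int_{q_0}^q\delta-sq=\int_z^\infty\Bigl[K_y(q)\bigl(K_y(q)-1-s\bigr)-C_y(q)\Bigr]dy+O(1).\tag{3}$$

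**(ii)** *Suppose that $P_r$ rises just before a breakpoint $b$, and let $y$ be a level with $P_r(b)<y<P_{n+1}(b)$. Then $K_y$ jumps after time $b$ and before $P_{n+1}$ next rises.*

**Proof.** (i) Suppose that the block $P_r=\dots=P_{r'}$ rises from height $y'$ to height $y''$. Each level in between has a jump from $K=n+1-r'$ to $K'=n+2-r$. The rise takes time $(K'-K)(y''-y')$, and during it $\delta=K'-1$. Hence $\int\delta$ is obtained by summing
$$(K'-K)(K'-1)=K'(K'-1)-K(K-1)-K(K'-K)$$
over the jumps at level $y$, and integrating in $y$. For $y>z$ we have $K_y(q_0)=0$, so this sum is $K_y(K_y-1)-C_y$. Also $q=\int_0^\infty K_y(q)\,dy$. The levels in $(0,z)$ contribute $O(1)$ to both integrals.

(ii) Choose $j$ with $P_j(b)<y<P_{j+1}(b)$. Just before $b$, the rising block lies in $\{1,\dots,j\}$. By (S3), the components $P_{j+1},\dots,P_{n+1}$ stay constant until $P_j$ reaches $P_{j+1}(b)$. By (S1) it does reach this height, and it passes $y$ on the way. ∎

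Next we identify the right side of (1) as a maximum. Put
$$\varepsilon=w-n,\qquad g(t)=\frac{t-\varepsilon/(1-t)}{w+t},\qquad \sigma=\max_{0\le t<1}g(t)=g(t_*).$$
Then $-1<-\varepsilon/w\le\sigma<1$, and
$$(1-\sigma)t-\sigma w-\frac{\varepsilon}{1-t}\le0\qquad(0\le t<1),\tag{4}$$
with equality at $t_*$. The left side of (4) is concave in $t$. So the maximum is at $t_*=0$, with $\sigma=-\varepsilon/w$, exactly when $1+\varepsilon/w\le\varepsilon$. This is the condition $w\ge w_n$. Otherwise $(1-t_*)^2=\varepsilon/(1-\sigma)$, and equality in (4) becomes
$$(w+1)(1-\sigma)-2\sqrt{\varepsilon(1-\sigma)}-w=0,$$
a quadratic equation for $\sqrt{1-\sigma}$. In both cases, the right side of (1) equals $n-1+\sigma$. It is continuous in $w$.

**Proof of the lower bound in Theorem 1.1.** Let $h=(w-1)/(n-1)>1$, fix $0<t\le1/h$, and put $\rho=1/t$. Start at $q_0=w+1$ from the point $(1,1,h,\dots,h)$ and make four moves:

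| move | rising block | from | to | $\delta$ |
|---|---|---|---|---|
| (a) | $P_2$ | $1$ | $h$ | $n-1$ |
| (b) | $P_2,\dots,P_{n+1}$ | $h$ | $\rho$ | $n-1$ |
| (c) | $P_3,\dots,P_{n+1}$ | $\rho$ | $\rho h$ | $n-2$ |
| (d) | $P_1$ | $1$ | $\rho$ | $n$ |

We arrive at $\rho\,(1,1,h,\dots,h)$, and repeat the cycle with all heights multiplied by $\rho$. The motion passes upwards only between coinciding components, so this defines a system. The ratio $P_1(q)/q$ is largest at the end of each cycle, where it equals $1/(w+1)$.

Let $G(q)=\int_{q_0}^q(\delta-n+1)$, so that $|G(q)|\le q$. The ratio $G(q)/q$ decreases during (c) and increases during (d). It is monotone during (a) and (b) together, since $G$ is constant there. Its lower limit is therefore attained along the ends of the moves (c).

In the $k$-th cycle, (c) takes time $\varepsilon\rho^k$ and (d) takes time $\rho^k-\rho^{k-1}$. At the end of the $k$-th move (c) we thus have
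$$q=\rho^k(w+t),\qquad G(q)=\rho^{k-1}-1-\varepsilon\sum_{j=1}^k\rho^j=\rho^k\Bigl(t-\frac\varepsilon{1-t}\Bigr)+O(1).$$
By (2) and Proposition 2.1, $\dim_H S_n(w)\ge n-1+g(t)$.

If $t_*=0$, let $t\to0$. Otherwise $t=t_*$ is admissible, because
$$(1-t_*)^2=\frac\varepsilon{1-\sigma}>\frac\varepsilon2>\frac{\varepsilon^2}{(1+\varepsilon)^2}\ge\frac{\varepsilon^2}{(w-1)^2}=\Bigl(1-\frac1h\Bigr)^2.$$
In either case $\dim_H S_n(w)\ge n-1+\sigma$. ∎

**Proof of the upper bound in Theorem 1.1.** By (2) and Proposition 2.1, we must show that $\underline\delta(P)\le s:=n-1+\sigma$ whenever $P_1\to\infty$ and $\limsup P_1(q)/q\le1/(w+1)$. Since $\sigma$ is continuous in $w$, we may decrease $w$ slightly and increase $q_0$, so as to have
$$0<P_1(q)\le\frac q{w+1}\qquad(q\ge q_0).\tag{5}$$
In particular, the components are never all equal.

*The scales.* Call an interval of linearity *low* if $P_1$ rises on it, and *high* if $P_{n+1}$ does. No interval is both. There are infinitely many of each kind, since $P_1$ and $P_{n+1}$ are unbounded. Group the low intervals into maximal runs with no high interval between them. Let the $k$-th run begin at $a_k$ and end at $b_k$, and put
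$$y_k=P_1(b_k),\qquad T_k=P_{n+1}(b_k).$$
Discard finitely many runs so that $y_0>z=P_{n+1}(q_0)$. The sequence $y_k$ increases strictly to infinity.

On $[a_k,b_k]$ we have $P_{n+1}=T_k$. On $[b_k,a_{k+1}]$ we have $P_1=y_k$, and $P_{n+1}$ rises at some time in this interval. Since $P_1$ stops rising at $b_k$, condition (S3) gives $P_2(b_k)=y_k$. Therefore
$$1\le K_y(a_k)\le K_y(b_k)\le n-1\qquad(y_k<y<T_k).\tag{6}$$
Define
$$E_k=\int_{y_k}^{T_k}K_y(b_k)\,dy,\qquad D_k=\int_{y_k}^{T_k}\bigl(K_y(b_k)-K_y(a_k)\bigr)dy,\qquad U_k=\sum_{j=1}^k(E_j+D_j).$$
Then $0\le D_k\le E_k$, and (5) gives $E_k=b_k-(n+1)y_k\ge\varepsilon y_k$.

*The costs.* We claim that
$$\int_z^\infty C_y(a_k)\,dy\ge n(y_{k-1}-z)+U_{k-1}.\tag{7}$$
Each level in $(z,y_{k-1})$ has jumped to $n+1$ by time $a_k$. That jump started from some $K$ with $1\le K\le n$, because the components are never all equal. Its cost is $K(n+1-K)\ge n$.

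Now let $1\le j<k$ and $y_j<y<T_j$. By (6), the jumps at level $y$ during $[a_j,b_j]$ cost at least $K_y(b_j)-K_y(a_j)$ in total. By Proposition 2.2(ii), there is a further jump during $[b_j,a_{j+1}]$, of cost at least $K_y(b_j)$. None of these jumps ends at $n+1$, since $P_1\le y_j$ at those times. So no jump has been counted twice, and integration gives (7).

*The estimate at one scale.* Write $K=K_y(a_k)$. The other term in the integrand of (3) is $K(K-1-s)=-K(n-K)-\sigma K$. It vanishes for $y>T_k$, and there are three remaining ranges.

- If $z<y<y_{k-1}$, then $K=n+1$ and the term equals $(n+1)(1-\sigma)$.
- If $y_{k-1}<y<y_k$, then $1\le K\le n$ and the term equals $-\sigma n-(n-K)(K-\sigma)\le-\sigma n$.
- If $y_k<y<T_k$, then (6) gives $K(n-K)\ge n-1\ge K_y(b_k)$. The term is at most $-K_y(b_k)-\sigma K_y(a_k)$.

Integrating and subtracting (7), we obtain
$$\Delta_s(a_k)\le(1-\sigma)y_{k-1}-\sigma ny_k-(1+\sigma)E_k+\sigma D_k-U_{k-1}+O(1).$$
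Put $t_k=y_{k-1}/y_k\in(0,1)$, and let $e_k,d_k,u_k$ denote $E_k,D_k,U_k$ divided by $y_k$. Then $\Delta_s(a_k)\le\alpha_ky_k+O(1)$, where
$$\alpha_k=(1-\sigma-u_{k-1})\,t_k-\bigl[\sigma n+(1+\sigma)e_k-\sigma d_k\bigr].\tag{8}$$

*Telescoping.* Suppose that $\underline\delta(P)>s$. Since $a_k\ge y_k\to\infty$, there are $\eta>0$ and $k_0$ such that $\alpha_k\ge\eta$ for all $k>k_0$.

The bracket in (8) is at least $\max(\sigma,0)$. For $\sigma>0$ this follows from $d_k\le e_k$. For $\sigma\le0$, the bracket is at least $\sigma n+(1+\sigma)\varepsilon=\sigma w+\varepsilon\ge0$. Hence $\alpha_k>0$ forces
$$0\le u_{k-1}<1-\sigma<2\qquad\text{and}\qquad t_k>\sigma\qquad(k>k_0).\tag{9}$$

Using $u_k=t_ku_{k-1}+e_k+d_k$, we rewrite (8) as
$$\alpha_k=\frac{t_k}{1-t_k}(u_k-u_{k-1})+\Bigl[(1-\sigma)t_k-\sigma n-\Bigl(\sigma+\frac1{1-t_k}\Bigr)e_k\Bigr]+\Bigl(\sigma-\frac{t_k}{1-t_k}\Bigr)d_k.$$
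The middle term is decreasing in $e_k$, and at $e_k=\varepsilon$ it is the left side of (4). So it is nonpositive. The last term is nonpositive by (9). Consequently, for all $N>k_0$,
$$\eta\log\frac{y_N}{y_{k_0}}=\eta\sum_{k=k_0+1}^N\log\frac1{t_k}\le\sum_{k=k_0+1}^N\frac{1-t_k}{t_k}\,\alpha_k\le\sum_{k=k_0+1}^N(u_k-u_{k-1})<2.$$
This is impossible, since $y_N\to\infty$. Thus $\underline\delta(P)\le s$. ∎

## 3. Extension to simultaneous approximation

Let $\widehat\lambda(\xi)$ be the supremum of those $\mu$ such that, for every large $Q$, some integer $1\le x\le Q$ satisfies $\max_i\|x\xi_i\|\le Q^{-\mu}$. For totally irrational $\xi$, Mahler's duality gives (see [9, 11])
$$\limsup_{q\to\infty}\frac q{L_{\xi,n+1}(q)}=1+\frac1{\widehat\lambda(\xi)}.\tag{10}$$

**Theorem 3.1.** *Let $n\ge2$ and $1/n<\mu<1$. The set of totally irrational $\xi\in\mathbb R^n$ with $\widehat\lambda(\xi)=\mu$ has packing dimension*
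$$\max\Bigl\{\Bigl\lfloor\frac1\mu\Bigr\rfloor,\ \frac{n^2(1-\mu)}{n-\mu}\Bigr\}.$$
*For $n\ge3$, this function equals $n-1$ at $\mu=\frac1{n-1}$, while its limit from the right is $n-1-\frac1{n^2-n-1}$.*

The case $n=2$ and the lower bounds are due to Das, Fishman, Simmons and Urbański [6]; we include a construction for completeness. They conjectured continuity in [5], and later observed in [6] that their lower bounds suggest this jump. The new part is the upper bound.

Throughout the proof, put $\nu=1/\mu$ and $p=\lfloor\nu\rfloor$. The second term of the maximum is $s_0=n^2(\nu-1)/(n\nu-1)<n$.

**Proof of the lower bound.** Let $\gamma=(\nu-1)/(n-1)\in(0,1)$ and $\rho>1/\gamma$. To raise a group of components to a given height, we always move its lowest members. Starting from $T(\gamma,\dots,\gamma,1,1)$, raise in turn:

1. $P_{n+1}$ to $\rho T$;
2. $P_{n+1-p},\dots,P_n$ to $\rho T$;
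3. $P_{n+1-p},\dots,P_{n+1}$ to $\rho^2T$;
4. $P_{n+1}$ to $\rho^3T$;
5. $P_1,\dots,P_n$ to $\gamma\rho^3T$;
6. $P_n$ to $\rho^3T$.

Repeat this cycle with values of $\rho$ tending to infinity. The result is a system with $P_1\to\infty$.

The local maxima of $q/P_{n+1}(q)$ are $p+1+O(1/\rho)$ after step 2 and $1+\nu$ after step 6. Its upper limit is therefore $1+\nu$. The average of $\delta$ tends to $p$ along the ends of step 3, and to $n^2\gamma/(1+n\gamma)=s_0$ along the ends of step 5. Now apply (10) and Proposition 2.1. ∎

**Proof of the upper bound.** Increase $\nu$ slightly without changing $p$. By (10) and Proposition 2.1, it suffices to consider a system with $P_1>0$ and $q\le(1+\nu)P_{n+1}(q)$ for all $q\ge q_0$. Fix a non-integer $s$ with $\max(p,s_0)<s<n$. We show that $\Delta_s$ is bounded above.

A rising block containing $P_{n+1}$ has at most $p+1$ members, so $\delta\le p<s$ whenever $P_{n+1}$ rises. As $P_{n+1}$ is unbounded, every maximal interval on which $\delta>s$ has a finite right endpoint $b$. It is enough to bound $\Delta_s(b)$ at these points.

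Put $T=P_{n+1}(b)$ and $K=K_y(b)$. Let $\chi=1$ if $K<s+1$, and $\chi=0$ otherwise. If $P_r$ is the lowest component rising just before $b$, then more than $s+1$ components have height at least $P_r(b)$. So every level $y<T$ with $\chi=1$ lies above $P_r(b)$. By Proposition 2.2(ii), it has another jump before $P_{n+1}$ next starts to rise, which happens at a time at most $(1+\nu)T$. Hence
$$\int_z^T(K+\chi-1-\nu)\,dy\le O(1).\tag{11}$$

Let $\kappa=s/(\nu-1)$. By (3) and (11), it suffices to prove for $z<y<T$ that
$$K(K-1-s)-C_y(b)\le\kappa(K+\chi-1-\nu),$$
or equivalently that
$$(K-1)(K-s)-C_y(b)\le\kappa(K-2+\chi).\tag{12}$$

Suppose first that there has been only one jump at level $y$. Then $K\le p+1$ and $\chi=1$. Since $s>p$ and $\nu<p+1$, we have $s+\kappa=s\nu/(\nu-1)\ge p+1\ge K$. This gives (12).

Suppose next that there have been several jumps. The last one costs at least $K-1$, so the left side of (12) is at most $(K-1)(K-1-s)$. If $\chi=1$, this is nonpositive and (12) holds. If $\chi=0$, then $x=K-1$ lies in $(s,n]$, and we need
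$$x(x-s)-\kappa(x-1)\le0.$$
This expression is convex in $x$. It is nonpositive at $x=s$ because $s>1$, and at $x=n$ because $s>s_0$. So (12) holds in every case, and $\overline\delta(P)\le s$. ∎

## References

[1] R. C. Baker, Singular $n$-tuples and Hausdorff dimension, *Math. Proc. Cambridge Philos. Soc.* 81 (1977), 377–385; II, ibid. 111 (1992), 577–584.

[2] Y. Bugeaud, Y. Cheung, N. Chevallier, Hausdorff dimension and uniform exponents in dimension two, *Math. Proc. Cambridge Philos. Soc.* 167 (2019), 249–284.

[3] Y. Cheung, Hausdorff dimension of the set of singular pairs, *Ann. of Math.* 173 (2011), 127–167.

[4] Y. Cheung, N. Chevallier, Hausdorff dimension of singular vectors, *Duke Math. J.* 165 (2016), 2273–2329.

[5] T. Das, L. Fishman, D. Simmons, M. Urbański, A variational principle in the parametric geometry of numbers, with applications to metric Diophantine approximation, *C. R. Math. Acad. Sci. Paris* 355 (2017), 835–846.

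[6] T. Das, L. Fishman, D. Simmons, M. Urbański, A variational principle in the parametric geometry of numbers, *Adv. Math.* 437 (2024), 109435.

[7] R. Kenyon, Y. Peres, B. Solomyak, Hausdorff dimension of the multiplicative golden mean shift, *C. R. Math. Acad. Sci. Paris* 349 (2011), 625–628.

[8] C. McMullen, The Hausdorff dimension of general Sierpiński carpets, *Nagoya Math. J.* 96 (1984), 1–9.

[9] D. Roy, On Schmidt and Summerer parametric geometry of numbers, *Ann. of Math.* 182 (2015), 739–786.

[10] B. P. Rynne, A lower bound for the Hausdorff dimension of sets of singular $n$-tuples, *Math. Proc. Cambridge Philos. Soc.* 107 (1990), 387–394.

[11] W. M. Schmidt, L. Summerer, Parametric geometry of numbers and applications, *Acta Arith.* 140 (2009), 67–91.

[12] K. Yu. Yavid, An estimate for the Hausdorff dimension of a set of singular vectors, *Dokl. Akad. Nauk BSSR* 31 (1987), 777–780.
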